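# A separable Banach space with a $C^\infty$ bump function and no $C^2$ norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Banach space with an unconditional basis that has a Lipschitz $C^\infty$ bump function depending locally on finitely many coordinates, but no equivalent norm with locally uniformly continuous derivative. Thus, for every $2\le k\le\infty$, a separable space with a $C^k$ bump need not have a $C^k$ norm. The space is not isomorphically polyhedral, which answers a question of Hájek and Johanis. It also has locally finite coverings by bounded convex bodies, but no locally finite tiling by such bodies.

## 1. Introduction

All spaces are real and all derivatives are Fréchet derivatives. A *bump* is a nonzero function with bounded support. A function $f$ *depends on finitely many coordinates near $x$* if there are a neighbourhood $U$ of $x$ and finitely many continuous linear functionals such that $f(y)=f(z)$ whenever these functionals agree at $y,z\in U$. If this holds near every point, $f$ is *LFC*. For norms, smoothness and the LFC property are required only away from $0$.

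A space is *polyhedral* if every finite-dimensional section of its unit ball is a polytope. De Bernardi [2] showed that every separable isomorphically polyhedral space has a dense set of polyhedral norms whose balls are the closed convex hulls of their extreme points. A basic problem behind results of this kind is to decide which spaces are isomorphically polyhedral. In the separable case the following characterization is known; see [3] for a recent nonseparable version of the part on tilings.

**Theorem A** (Fonf [8], Hájek [10]). *For a separable Banach space, the existence of any one of the following implies the existence of the others: an equivalent polyhedral norm; an equivalent LFC norm; an equivalent $C^\infty$ LFC norm; a locally finite tiling by bounded convex bodies.*

A smooth or LFC norm gives a bump of the same kind. This paper concerns the converse, which asks whether convexity can be recovered.

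**Problem 1.** Let $2\le k\le\infty$. Does every separable Banach space with a $C^k$ bump have an equivalent $C^k$ norm?

This is a long-standing problem of renorming theory. It is recorded, for example, in the introduction of [16]; see [4] for background. The best previous results are as follows.

- For $k=1$ the answer is yes: both conditions are equivalent to separability of the dual [4].
- A space that does not contain $c_0$ and has a bump with locally uniformly continuous derivative is superreflexive (Fabian, Whitfield and Zizler [6]). It therefore has a uniformly smooth norm.
- Haydon [15, 16, 17] found spaces with a $C^\infty$ bump and no Gâteaux smooth norm. Such spaces are necessarily nonseparable.

**Problem 2.** Is every separable Banach space with a $C^\infty$ LFC bump isomorphically polyhedral?

Like polyhedral spaces, such spaces are $c_0$-saturated [19] and Asplund [7]. Hájek and Johanis [12] showed that, in a space with a Schauder basis, a continuous LFC bump yields a $C^\infty$ LFC bump. In [13] they constructed an Orlicz space with a $C^\infty$ LFC bump that embeds in no $C(K)$ with $K$ scattered, and proposed it as a possible counterexample.

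To the best of my knowledge both problems have remained open. We answer both in the negative with one space.

**Theorem 1.** *There is a Banach space $X$ with a $1$-unconditional Schauder basis and the following properties.*

**(a)** *For every $\varepsilon>0$ there is a $1$-Lipschitz, $C^\infty$, LFC function $F:X\to\mathbb R$ with $|F(x)-\|x\||\le\varepsilon$ for all $x\in X$. In particular, $X$ has a Lipschitz $C^\infty$ LFC bump.*

**(b)** *For every equivalent norm on $X$ there is a point $x\ne0$ such that the norm does not have a uniformly continuous derivative on any neighbourhood of $x$, and does not depend on finitely many coordinates near $x$.*

**(c)** *If $\Phi:X\to\mathbb R$ is convex and has a locally uniformly continuous derivative, then $\{\Phi<\Phi(0)+1\}$ is unbounded.*

**Corollary 2.**

1. *For every $2\le k\le\infty$, $X$ has a $C^k$ bump and no equivalent $C^k$ norm.*
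2. *$X$ is not isomorphically polyhedral. Nevertheless, it has a closed bounded neighbourhood of $0$ all of whose finite-dimensional sections are finite unions of polytopes.*
3. *For every $\varepsilon>0$, $X$ has a locally finite covering by closed convex bodies of diameter at most $\varepsilon$. It has no locally finite tiling by bounded convex bodies.*

Fonf and Zanco [9] proved that a locally finite covering by bounded weakly closed sets forces $c_0$-saturation. Part 3 shows that it does not force polyhedrality, even when the sets are convex.

**Idea of the proof.** The norm of $X$ is a weighted supremum of $L_p$-norms with respect to measures made of many nested layers. A locally finite system of nonconvex constraints prevents a vector from being large on many layers at once, and this forces its norm to be bounded (Section 3). A convex function cannot impose such a restriction, because the layers can be built separately and then averaged (Section 4).

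The limit argument in Theorem 10 is in the spirit of Erdős [5] and Leung [18]. The smooth case of Lemma 7 is the convex case of a theorem of Hájek [11] on functions on $c_0$; we give a short direct proof. The proof of Theorem 1 is self-contained, and Theorem A is used only for Corollary 2.

## 2. The space

Let $\mathbb N=\{1,2,\dots\}$. Intervals of indices are understood as subsets of $\mathbb N$. For a sequence $x$ and $E\subset\mathbb N$ we write $Ex=1_E\cdot x$, and $P_Nx=[1,N]x$.

### Parameters

Put $a_0=1$ and define, for $k\ge0$,
$$
p_k=2^k,\qquad L_k=2\Big(\frac2{a_k}\Big)^{p_k},\qquad a_{k+1}=\frac{a_k}{2L_k},\qquad T_k=a_{k+1}^{-p_k},\qquad \theta_k=\frac{a_{k+1}}{L_k}.
$$
The numbers $1/a_k$, $L_k$ and $T_k$ are positive integers. The sequences $(a_k)$ and $(\theta_k)$ decrease, and $\theta_k<1$.

Let $S$ be the rooted tree in which every node of level $k$ has $T_k$ children. The level of $s$ is $|s|$, and the root $o$ has level $0$. Fix a map $\sigma:\mathbb N\to S$ such that every node has infinitely many preimages and
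$$d(n):=|\sigma(n)|<n\qquad(n\in\mathbb N).$$
To obtain one, take any map with all fibres infinite and redefine $\sigma(n)=o$ whenever $|\sigma(n)|\ge n$. Put
$$
\Gamma_s=\{n:\sigma(n)\text{ is }s\text{ or a descendant of }s\},\qquad I_n=[d(n),n).
$$
For each $k$, the sets $\Gamma_s$ with $|s|=k$ are pairwise disjoint.

### Towers

Let $\mathcal M$ be a family of finitely supported probability measures on $\mathbb N$. The only *$\mathcal M$-tower of height $0$* is the zero measure. An *$\mathcal M$-tower of height $\ell+1$* is a measure
$$
\tau=\mu+\sum_{n\in\operatorname{supp}\mu}\mu(n)\,\tau_n, \tag{1}
$$
where $\mu\in\mathcal M$ and each $\tau_n$ is an $\mathcal M$-tower of height $\ell$ with $\operatorname{supp}\tau_n\subset I_n$. By induction, a tower of height $\ell\ge1$ is $\ell$ times a convex combination of members of $\mathcal M$.

**Lemma 3.** *Let $A\subset\mathbb N$ and $\varepsilon\ge0$. Suppose that $\nu(A\cap I_n)\le\varepsilon$ for all $n\in A$ and $\nu\in\mathcal M$. Then $\tau(A)\le1+\ell\varepsilon$ for every $\mathcal M$-tower $\tau$ of height $\ell$.*

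*Proof.* This is clear for height $0$. For $\tau$ as in (1),
$$\tau(A)=\sum_n\mu(n)\big(1_A(n)+\tau_n(A)\big).$$
If $n\in A$, then $\tau_n(A)=\tau_n(A\cap I_n)\le\ell\varepsilon$. If $n\notin A$, then $\tau_n(A)\le1+\ell\varepsilon$ by induction. In both cases the bracket is at most $1+\ell\varepsilon$. ∎

### The norm

Let $(\mathcal M_s)_{s\in S}$ be the smallest system of families of measures satisfying the following two rules.

- **(M1)** If $\sigma(n)=s$, then $\delta_n\in\mathcal M_s$.
- **(M2)** If $|s|=k$ and, for each child $t$ of $s$, $\tau_t$ is an $\mathcal M_t$-tower of height $L_k$, then
$$\frac1{T_kL_k}\sum_t\tau_t\in\mathcal M_s.$$

Every member of $\mathcal M_s$ has one of these two forms and is a finitely supported probability measure on $\Gamma_s$. Write $\mathcal M^k=\bigcup_{|s|=k}\mathcal M_s$. The rules give the following decomposition property.

**(D)** Every member of $\mathcal M^k$ is either some $\delta_n$ with $d(n)=k$, or a convex combination of members of $\mathcal M^{k+1}$.

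For finitely supported $x$ define
$$
N_k(x)=\sup_{\mu\in\mathcal M^k}\|x\|_{L_{p_k}(\mu)},\qquad \|x\|=\sup_{k\ge0}a_kN_k(x).
$$
We have $N_k(x)\le\|x\|_\infty$ and $\|x\|\ge a_{d(n)}|x_n|$, so $\|\cdot\|$ is a norm. Let $X$ be the completion. The unit vectors $(e_n)$ form a $1$-unconditional basis of $X$, and we identify vectors with their coefficient sequences.

**Lemma 4.** *If $x$ is finitely supported in $\Gamma_s$, then $\|x\|\le a_{|s|}\|x\|_\infty$. In particular, $\|e_n\|=a_{d(n)}$.*

*Proof.* Let $k=|s|$. For $j\ge k$ we have $a_jN_j(x)\le a_k\|x\|_\infty$.

Suppose $k\ge1$. By (M1) and (M2), $\mu(\Gamma_s)\le1/T_{k-1}$ for every $\mu\in\mathcal M^{k-1}$. By (D) and downward induction, the same holds for $\mu\in\mathcal M^j$ whenever $j<k$. For such $j$,
$$N_j(x)\le T_{k-1}^{-1/p_j}\|x\|_\infty\le T_{k-1}^{-1/p_{k-1}}\|x\|_\infty=a_k\|x\|_\infty .$$
Since $a_j\le1$, the lemma follows. ∎

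## 3. The smooth bump

For $n\in\mathbb N$ and $1\le k<n$ put
$$
\begin{aligned}
U_{0,n}&=\{x\in X:\ \|x_ne_n\|>1\},\\
U_{k,n}&=\{x\in X:\ \|[k,n)x\|>1,\ \ \|I_nx\|>\theta_k,\ \ |x_n|>1\}.
\end{aligned}
$$
Let
$$W_n=\bigcup_{0\le k<n}U_{k,n},\qquad R=X\setminus\bigcup_nW_n .$$
Membership in $W_n$ depends only on the first $n$ coordinates, and is preserved when their absolute values increase. Hence $P_NR\subset R$ for all $N$. Clearly $B_X\subset R$.

**Proposition 5.** $R\subset6B_X$.

*Proof.* It suffices to consider finitely supported $x\in R$. We show that, for every $k\ge1$,
$$a_{k-1}N_{k-1}(x)\le3+\tfrac12\|x\|. \tag{2}$$
Taking the supremum over $k$ then gives $\|x\|\le6$.

Since $d(n)<n$, every member of $\mathcal M^{k-1}$ is supported in $[k,\infty)$. So (2) holds if $\|[k,\infty)x\|\le1$. Otherwise, let $m\ge k$ be least with $\|[k,m]x\|>1$. Since $x\notin U_{0,m}$, we have $\|[k,m]x\|\le2$. Put
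$$A=\{n>m:|x_n|>1\}.$$

Let $n\in A$. Then $\|[k,n)x\|>1$ and $x\notin U_{k,n}$, so $\|I_nx\|\le\theta_k$. This has two consequences. First, $d(n)>k$, since otherwise $I_n\supset[k,n)$ and $\|I_nx\|>1$. Second, for every $\nu\in\mathcal M^{k+1}$,
$$\nu(A\cap I_n)\le\int_{I_n}|x|\,d\nu\le N_{k+1}(I_nx)\le\frac{\theta_k}{a_{k+1}}=\frac1{L_k}.$$

It follows that $\mu(A)\le2/L_k$ for every $\mu\in\mathcal M^k$. Indeed, $\mu(A)=0$ if $\mu$ has the form (M1). If $\mu$ has the form (M2), then each of its towers gives $A$ mass at most $2$, by Lemma 3.

Since $p_k=2p_{k-1}$, the Cauchy–Schwarz inequality gives, for $\mu\in\mathcal M^k$,
$$
\|Ax\|_{L_{p_{k-1}}(\mu)}\le\mu(A)^{1/p_k}\|x\|_{L_{p_k}(\mu)}\le\frac{a_k}2N_k(x)\le\frac12\|x\|.
$$
This bound passes to convex combinations of such measures. Moreover, $A$ contains no $n$ with $d(n)=k-1$. By (D), therefore, $N_{k-1}(Ax)\le\frac12\|x\|$.

Finally, write $[k,\infty)x=[k,m]x+Ax+z$, where $\|z\|_\infty\le1$. The three terms contribute at most $2$, $\frac12\|x\|$ and $1$ to $a_{k-1}N_{k-1}(x)$. This proves (2). ∎

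**Lemma 6.** *The family $(W_n)$ is locally finite in $X$.*

*Proof.* Given $x\in X$, choose $K$, then $D$, then $N$ in $\mathbb N$ so that $y=x$ satisfies
$$\|[K,\infty)y\|<1,\qquad\|[D,\infty)y\|<\theta_K,\qquad\|(N,\infty)y\|<a_D. \tag{3}$$
These inequalities define an open neighbourhood of $x$. Let $y$ satisfy them.

If $y\in U_{0,n}$, the third inequality gives $n\le N$. Suppose that $y\in U_{k,n}$ with $k\ge1$. The first inequality gives $k<K$. Then $\|I_ny\|>\theta_K$, so the second gives $d(n)<D$. Then $\|y_ne_n\|>a_{d(n)}\ge a_D$, so the third gives $n\le N$. Thus the neighbourhood (3) misses $W_n$ for all $n>N$. ∎

### Proof of Theorem 1(a)

Let $f=\operatorname{dist}(\cdot,R)$. This function is $1$-Lipschitz, and $\|x\|-6\le f(x)\le\|x\|$. We claim that
$$f(y)=f(P_Ny)\qquad\text{whenever } y\notin\bigcup_{n>N}W_n. \tag{4}$$

We have $f(P_Ny)\le f(y)$ because $P_N$ is a contraction with $P_NR\subset R$. For the converse, let $u\in R$ and define $z\in X$ as follows. For $n\le N$, let $z_n$ be the point of the real interval $[-|y_n|,|y_n|]$ nearest to $u_n$. For $n>N$, let $z_n=y_n$.

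Since $|P_Nz|\le|u|$, we have $z\notin W_n$ for $n\le N$. Since $|z|\le|y|$, we have $z\notin W_n$ for $n>N$. Hence $z\in R$. Also $|y-z|\le|P_Ny-u|$ coordinatewise, so $f(y)\le\|P_Ny-u\|$. This proves (4).

We now smooth $f$ by the standard infinite convolution (compare [6]). The set
$$Q=\Big\{\sum_n z_ne_n:\ |z_n|\le2^{-n}\Big\}$$
is a compact subset of $B_X$. Let $\lambda$ be the product probability measure on $Q$ whose $n$-th factor has a $C^\infty$ density $\varphi_n$ supported in $[-2^{-n},2^{-n}]$. Put
$$F_0(x)=\int_Qf(x-z)\,d\lambda(z).$$
Then $F_0$ is $1$-Lipschitz and $|F_0(x)-\|x\||\le7$.

Fix $x$. By Lemma 6 and the compactness of $x-Q$, there are $r>0$ and $N$ such that $y-Q$ misses $\bigcup_{n>N}W_n$ whenever $\|y-x\|<r$. For such $y$, (4) gives
$$F_0(y)=\int_{\mathbb R^N}f\Big(\sum_{n\le N}(y_n-z_n)e_n\Big)\prod_{n\le N}\varphi_n(z_n)\,dz .$$
This is a $C^\infty$ function of $(y_1,\dots,y_N)$. So $F_0$ is $C^\infty$ and LFC, and $F(x)=\frac\varepsilon7F_0(7x/\varepsilon)$ has the required properties.

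To obtain the bump, compose $F_0$ with a $C^\infty$ function on $\mathbb R$ equal to $1$ on $(-\infty,7]$ and to $0$ on $[8,\infty)$. ∎

## 4. Convex functions on $X$

Call a function $\Phi:X\to\mathbb R$ *flat at $x$* if there is $r>0$ such that
$$
\liminf_{n\to\infty,\ \sigma(n)=s}\Phi(y+he_n)\le\Phi(y) \tag{5}
$$
whenever $\|y-x\|<r$, $s\in S$, $h>0$ and $ha_{|s|}<r$.

### 4.1. Smoothness implies flatness

**Lemma 7.** *Let $\Phi:X\to\mathbb R$ be convex and continuous. Suppose that $\Phi$ depends on finitely many coordinates near $x$, or has a uniformly continuous derivative on a neighbourhood of $x$. Then $\Phi$ is flat at $x$.*

*Proof.* Choose $r>0$ so that the hypothesis holds on the open ball $B(x,2r)$. Take $y,s,h$ as in (5), and put $u_n=he_n$ for $n\in\sigma^{-1}(s)$. By Lemma 4, for distinct indices $n_i$,
$$\Big\|\sum_ib_iu_{n_i}\Big\|\le r\max_i|b_i|. \tag{6}$$
In particular, $u_n\to0$ weakly.

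Suppose first that on $B(x,2r)$ the function $\Phi$ depends only on the value of a bounded operator $J:X\to\mathbb R^m$. Using a linear right inverse of $J$ on its range, choose $w_n$ with $Jw_n=Ju_n$ and $\|w_n\|\to0$. For large $n$ we have $\Phi(y+u_n)=\Phi(y+w_n)$, which tends to $\Phi(y)$.

Now suppose that $\Phi'$ is uniformly continuous, and hence bounded, on $B(x,2r)$. Fix a free ultrafilter $\mathcal U$ on $\sigma^{-1}(s)$. For $b\in[-1,1]^m$ put
$$G(b)=\lim_{n_1,\mathcal U}\cdots\lim_{n_m,\mathcal U}\Phi\Big(y+\sum_{i=1}^mb_iu_{n_i}\Big).$$
The function $G$ is convex on each cube and is unchanged when zero entries are inserted. By (6), it is bounded and Lipschitz for the supremum norm, uniformly in $m$. By (6) and the uniform continuity of $\Phi'$, there is a function $\rho(\eta)=o(\eta)$, independent of $m$, such that
$$G(b+v)+G(b-v)\le2G(b)+\rho(\eta) \tag{7}$$
whenever $b\pm v\in[-1,1]^m$ and $\|v\|_\infty\le\eta$.

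Deleting an entry of $b$ does not increase $G$. To see this, replace the entry $b_i$ by a block of $q$ entries, one equal to $b_i$ and the others zero. Each of the $q$ possible placements has value $G(b)$. By convexity, replacing $b_i$ by $q$ entries equal to $b_i/q$ gives a value at most $G(b)$. Now let $q\to\infty$ and use the uniform Lipschitz bound.

Let $g_m(t)=G(t,\dots,t)$, with $m$ entries. By the deletion property, $g_m(t)$ increases to a finite limit $g(t)$. Let $0\le t<t+\eta\le1$. Apply (7) to $b=(t,\dots,t)\in\mathbb R^{2m}$, with $v$ equal to $\eta$ on the first $m$ entries and zero on the rest. Deleting half of the entries of $b+v$ and of $b-v$ gives
$$g_m(t+\eta)+g_m(t)\le2g_{2m}(t)+\rho(\eta).$$
Letting $m\to\infty$ yields $g(t+\eta)\le g(t)+\rho(\eta)$. Hence $g(1)\le g(0)+q\rho(1/q)$ for every $q\in\mathbb N$, and so
$$\lim_{n,\mathcal U}\Phi(y+u_n)=g_1(1)\le g(1)\le g(0)=\Phi(y).$$
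This implies (5). ∎

### 4.2. Building towers by averaging

For the rest of this section, fix a convex function $\Phi:X\to\mathbb R$.

We will interleave several constructions of finite sets, and a game keeps track of the order of choices. In each round, Builder either stops or announces an integer $j\ge0$. In the latter case, Opponent names an integer $N$. Builder then picks some $n>N$ with $d(n)=j$, larger than all his earlier picks.

We say that *Builder can produce* a set with a given property if he has a strategy that, against every play of Opponent, stops after finitely many rounds with the set of picks having that property. In particular, such a set then exists.

Builder can run a strategy as a subroutine and keep all its picks above any prescribed bound. To do so, he passes to it the maximum of that bound and Opponent's number. In particular, he can run strategies one after another.

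Let $x\in X$, $s\in S$ and $h>0$. Call the triple $(x,s,h)$ *good* if, for every $\varepsilon>0$, Builder can produce a set $B$ such that
$$B=\operatorname{supp}\mu\ \text{ for some }\mu\in\mathcal M_s,\qquad\Phi(x+h1_B)<\Phi(x)+\varepsilon.$$

**Lemma 8.** *Let $y\in X$, $t\in S$, $h>0$ and $L\in\mathbb N$. Suppose that $(y+Lh1_A,\,t,\,Lh)$ is good for every finite $A\subset\Gamma_t$. Then, for every $\varepsilon>0$, Builder can produce the support $B$ of an $\mathcal M_t$-tower of height $L$ such that*
$$\Phi(y+h1_B)<\Phi(y)+\varepsilon.$$

*Proof.* Call a finite set $A\subset\Gamma_t$ *cheap* if $\Phi(y+Lh1_A)<\Phi(y)+\varepsilon$. The empty set is cheap.

For a cheap set $A$, apply the hypothesis with the positive tolerance $\Phi(y)+\varepsilon-\Phi(y+Lh1_A)$, keeping all picks above $A$. This gives:

**(∗)** If $A$ is cheap, Builder can produce a set $C=\operatorname{supp}\mu$, with $\mu\in\mathcal M_t$, such that $A\cup C$ is cheap.

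*Claim.* Let $\ell\ge0$ and let $A_1,\dots,A_\ell$ be cheap. Then Builder can produce the support $B$ of an $\mathcal M_t$-tower of height $\ell$ that has a partition $B=B_1\sqcup\dots\sqcup B_\ell$ with every $A_i\cup B_i$ cheap.

For $\ell=0$, Builder stops at once. Assume the claim for $\ell$, and let $A_1,\dots,A_{\ell+1}$ be cheap. Let $\Sigma$ be the strategy given by (∗) for $A_{\ell+1}$. Builder privately simulates $\Sigma$. He also maintains $\ell$ *current* cheap sets, initially $A_1,\dots,A_\ell$. Whenever $\Sigma$ announces an integer $j$, he takes the following two steps.

1. He postpones the announcement. In the real game he runs the strategy of the inductive hypothesis for the current sets, keeping its picks above $j$ and above all his earlier picks. This yields the support of a tower $\tau'$ of height $\ell$, partitioned into $\ell$ pieces. He adds the $i$-th piece to the $i$-th current set. The current sets remain cheap.

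2. He now announces $j$ in the real game and receives a number $N$. He passes to $\Sigma$ the maximum of $N$ and all his picks so far. The strategy $\Sigma$ returns some $n$ with $d(n)=j$, and he picks this $n$. He sets $\tau_n=\tau'$. By construction, $\operatorname{supp}\tau_n\subset[j,n)=I_n$.

Builder stops when $\Sigma$ stops. The simulated play is legal, so it is finite. Each run of step 1 is finite too, so the real play is finite.

The picks made in step 2 form a set $B_{\ell+1}=\operatorname{supp}\mu$, where $\mu\in\mathcal M_t$ and $A_{\ell+1}\cup B_{\ell+1}$ is cheap. The set of all picks is the support of $\mu+\sum_n\mu(n)\tau_n$, which is a tower of height $\ell+1$. For $i\le\ell$, let $B_i$ be the union of the $i$-th pieces from all runs of step 1. Then $A_i\cup B_i$ is the final $i$-th current set, so it is cheap. The sets $B_1,\dots,B_{\ell+1}$ are disjoint because all picks are distinct. This proves the claim.

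Apply the claim with $\ell=L$ and every $A_i$ empty. The sets $B_1,\dots,B_L$ are then cheap, and convexity gives
$$\Phi(y+h1_B)\le\frac1L\sum_{i=1}^L\Phi(y+Lh1_{B_i})<\Phi(y)+\varepsilon.\qquad∎$$

**Lemma 9.** *Suppose that $(x,s,h)$ is not good, and let $k=|s|$. Then there are a child $t$ of $s$ and a point $x'$ with $\|x'-x\|\le2ha_k$ such that $(x',t,L_kh)$ is not good.*

*Proof.* Suppose that all such triples $(x',t,L_kh)$ are good. Let $t$ be a child of $s$, and let $E\subset\Gamma_s$ and $A\subset\Gamma_t$ be finite. By Lemma 4,
$$\|h1_E+L_kh1_A\|\le ha_k+L_kha_{k+1}=\tfrac32ha_k .$$
So Lemma 8 applies, with $L=L_k$, to every child $t$ and every point $y=x+h1_E$ with $E\subset\Gamma_s$ finite.

Let $\varepsilon>0$, list the children as $t_1,\dots,t_{T_k}$, and put $y^0=x$. For $i=1,\dots,T_k$ in turn, Builder produces the support $E_i\subset\Gamma_{t_i}$ of an $\mathcal M_{t_i}$-tower of height $L_k$ such that $y^i=y^{i-1}+h1_{E_i}$ satisfies
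$$\Phi(y^i)<\Phi(y^{i-1})+\varepsilon/T_k.$$
This is possible because the sets $E_i$ are disjoint, so each $y^{i-1}$ has the form $x+h1_E$.

By (M2), $B=\bigcup_iE_i$ is the support of a member of $\mathcal M_s$. Also $\Phi(x+h1_B)<\Phi(x)+\varepsilon$. Thus $(x,s,h)$ is good, a contradiction. ∎

### 4.3. Flat convex functions are not coercive

**Theorem 10.** *If $\Phi:X\to\mathbb R$ is convex and flat at every point, then $\{\Phi<\Phi(0)+1\}$ is unbounded.*

*Proof.* Fix $h>0$, and suppose that $(0,o,h)$ is not good. Starting from this triple, Lemma 9 gives triples $(x^k,s_k,h_k)$ for $k\ge0$, none of them good, with
$$|s_k|=k,\qquad h_{k+1}=L_kh_k,\qquad\|x^{k+1}-x^k\|\le2h_ka_k .$$
Since $L_ka_{k+1}=a_k/2$, we have $h_ka_k=2^{-k}h$. Hence $(x^k)$ converges to some $x\in X$.

Let $r$ witness flatness at $x$. Choose $k$ with $\|x^k-x\|<r$ and $h_ka_k<r$. By (5), for every $\varepsilon>0$ there are infinitely many $n$ with
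$$\sigma(n)=s_k\qquad\text{and}\qquad\Phi(x^k+h_ke_n)<\Phi(x^k)+\varepsilon.$$
Builder can announce $k$, pick such an $n$, and stop. Since $\delta_n\in\mathcal M_{s_k}$, the triple $(x^k,s_k,h_k)$ is good, a contradiction.

So $(0,o,h)$ is good. In particular, there is $\mu\in\mathcal M_o$ such that $z=h1_{\operatorname{supp}\mu}$ satisfies $\Phi(z)<\Phi(0)+1$. We have $\|z\|\ge\int|z|\,d\mu=h$, and $h$ was arbitrary. ∎

### Proof of Theorem 1(b) and (c)

Part (c) follows from Lemma 7 and Theorem 10.

For (b), let $\|\cdot\|'$ be an equivalent norm and put $\Phi=\max\{\|\cdot\|',1\}$. This convex function has bounded sublevel sets. By Theorem 10, it fails to be flat at some point $x$. Since $\Phi$ is constant near $0$, we have $x\neq0$.

Flatness is preserved by composition with a continuous nondecreasing function, so $\|\cdot\|'$ is not flat at $x$ either. Lemma 7, applied to $\|\cdot\|'$, now gives (b). ∎

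## 5. Proof of Corollary 2

A $C^2$ function has a locally Lipschitz derivative, so part 1 follows from Theorem 1(a) and (b). By Theorem 1(b), $X$ has no equivalent LFC norm. Theorem A then gives the negative assertions in parts 2 and 3.

For the positive assertions, let $X_n=P_nX$. In $X_n$, choose a locally finite family of closed cubes of diameter at most $1/(2n)$, each meeting $W_n$, whose interiors cover $W_n\cap X_n$. Let $\mathcal D$ consist of the preimages of these cubes under $P_n$, for all $n$.

Every point of such a preimage is within $1/(2n)$ of $W_n$. By Lemma 6, the countable family $\mathcal D$ is therefore locally finite. Its members miss $\frac12B_X$, and their interiors cover $X\setminus R$.

*Part 2.* The set $P=X\setminus\bigcup_{D\in\mathcal D}\operatorname{int}D$ is closed, and $\frac12B_X\subset P\subset6B_X$. Given a finite-dimensional affine subspace $Y$, take a polytope $C\subset Y$ containing $Y\cap6B_X$. Only finitely many members of $\mathcal D$ meet $C$. The complement of the interior of each is a finite union of closed half-spaces. Hence $P\cap Y=P\cap C$ is a finite union of polytopes.

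*Part 3.* Let $(z_i)$ be a dense sequence in $X$. Consider the closed convex sets
$$(z_i+6B_X)\cap\bigcap_{j<i}(z_j+D_j),\qquad i\in\mathbb N,\quad D_1,\dots,D_{i-1}\in\mathcal D. \tag{8}$$
They cover $X$: given $x$, take the least $i$ with $x\in z_i+R$.

For fixed $i$, the sets (8) form a locally finite family. If $\|x-z_j\|<\frac12$, then the neighbourhood $z_j+\frac12B_X$ of $x$ misses all the sets (8) with $i>j$. So the whole family is locally finite.

Enumerate its nonempty members, and replace the $m$-th by its closed $1/m$-neighbourhood. This gives a locally finite covering by closed convex bodies of diameter at most $14$. Rescaling completes the proof. ∎

## 6. Sharpness

The space $X$ is separable and has a $C^1$ bump, so it has an equivalent $C^1$ norm. Thus "uniformly continuous" cannot be replaced by "continuous" in Theorem 1(b).

By [6], every space satisfying Theorem 1(a) and (b) must contain $c_0$. The construction therefore leaves open the restriction of Problem 1 to spaces that do not contain $c_0$. For the classical smooth norms on such spaces, and on $c_0$ itself, see [1, 4, 14].

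## References

1. R. Bonic, J. Frampton, *Smooth functions on Banach manifolds*, J. Math. Mech. 15 (1966), 877–898.
2. C. A. De Bernardi, *Unit balls of polyhedral Banach spaces with many extreme points*, arXiv:2303.10023.
3. C. A. De Bernardi, H. del Río, T. Russo, J. Somaglia, *Polyhedral normed spaces: the structural theorem and locally finite tilings*, arXiv:2609.29279.
4. R. Deville, G. Godefroy, V. Zizler, *Smoothness and Renormings in Banach Spaces*, Longman, 1993.
5. P. Erdős, *The dimension of the rational points in Hilbert space*, Ann. of Math. 41 (1940), 734–736.
6. M. Fabian, J. H. M. Whitfield, V. Zizler, *Norms with locally Lipschitzian derivatives*, Israel J. Math. 44 (1983), 262–276.
7. M. Fabian, V. Zizler, *A note on bump functions that locally depend on finitely many coordinates*, Bull. Austral. Math. Soc. 56 (1997), 447–451.
8. V. P. Fonf, *Three characterizations of polyhedral Banach spaces*, Ukrainian Math. J. 42 (1990), 1145–1148.
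9. V. P. Fonf, C. Zanco, *Covering a Banach space*, Proc. Amer. Math. Soc. 134 (2006), 2607–2611.
10. P. Hájek, *Smooth norms that depend locally on finitely many coordinates*, Proc. Amer. Math. Soc. 123 (1995), 3817–3821.
11. P. Hájek, *Smooth functions on $c_0$*, Israel J. Math. 104 (1998), 17–27.
12. P. Hájek, M. Johanis, *Smoothing of bump functions*, J. Math. Anal. Appl. 338 (2008), 1131–1139.
13. P. Hájek, M. Johanis, *Polyhedrality in Orlicz spaces*, Israel J. Math. 168 (2008), 167–188.
14. P. Hájek, M. Johanis, *Smooth Analysis in Banach Spaces*, De Gruyter, 2014.
15. R. Haydon, *A counterexample to several questions about scattered compact spaces*, Bull. London Math. Soc. 22 (1990), 261–268.
16. R. Haydon, *Smooth functions and partitions of unity on certain Banach spaces*, Quart. J. Math. Oxford 47 (1996), 455–468; arXiv:math/9509216.
17. R. Haydon, *Trees in renorming theory*, Proc. London Math. Soc. 78 (1999), 541–584.
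18. D. H. Leung, *Some isomorphically polyhedral Orlicz sequence spaces*, Israel J. Math. 87 (1994), 117–128.
19. J. Pechanec, J. H. M. Whitfield, V. Zizler, *Norms locally dependent on finitely many coordinates*, An. Acad. Brasil. Ciênc. 53 (1981), 415–417.
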